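\documentclass[a4paper,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Sch}{\mathsf{P}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hx}{\hat{x}}
\newcommand{\hy}{\hat{y}}
\newcommand{\hz}{\hat{z}}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\CO}{CO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Span}{Span}

\title[Essential actions of non-amenable groups]{Essential conformal actions of non-amenable groups on compact Lorentz manifolds}
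\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Lorentzian Lichnerowicz conjecture for every smooth compact Lorentz manifold of dimension at least $3$ whose conformal group is not amenable: either this group preserves a smooth metric in the conformal class, or the manifold is conformally flat. The group is not assumed to be connected, so the result applies for instance to discrete free groups of conformal transformations. The proof uses random products of conformal maps in place of Gromov's theory of analytic rigid structures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A group of conformal transformations of a pseudo-Riemannian manifold $(M,g)$ is \emph{inessential} if it preserves a smooth metric conformal to $g$, and \emph{essential} otherwise. By the theorem of Ferrand and Obata \cite{Fe,Ob}, the round sphere is the only compact Riemannian manifold with essential conformal group. Frances showed that infinitely many topological types occur in Lorentz signature \cite{Fr05}, and that in higher signature essential structures need not even be conformally flat \cite{Fr15}. This leaves the following problem.

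\begin{conj}[Lorentzian Lichnerowicz conjecture]
A compact connected Lorentz manifold of dimension at least $3$ with essential conformal group is conformally flat.
\end{conj}

Pecastaing obtained this conclusion when a connected group locally isomorphic to $\PSL(2,\R)$ acts essentially, first for analytic metrics \cite{Pe17} and then for smooth ones \cite{Pe18}. For analytic metrics, it is also known when $\pi_1(M)$ is finite \cite{MP}, when $\dim M=3$ and the identity component is essential \cite{FM}, and when a conformal vector field is locally essential \cite{DFMPZ}. Quotients of conformally homogeneous spaces are treated in \cite{Me}, and actions of cocompact lattices of higher rank in \cite{Pe20}.

All these proofs have a Lie algebra at their disposal. It is given by the hypothesis, or it is produced by Gromov's Frobenius theorem, which for smooth metrics is available only on an open dense set. Here we consider smooth metrics and groups that may be discrete. A connected Lie group contains a local copy of $\PSL(2,\R)$ exactly when it is not amenable. We show that non-amenability alone is enough.

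\begin{thm}\label{thm:main}
Let $(M^n,g)$, $n\geq 3$, be a smooth compact connected Lorentz manifold, and assume that the Lie group $\Conf(M,g)$ is not amenable. Then
\begin{itemize}
\item either $\Conf(M,g)$ is inessential;
\item or $(M,g)$ is conformally flat.
\end{itemize}
\end{thm}

The hypothesis holds as soon as $\Conf(M,g)$ has a closed non-amenable subgroup, such as a discrete non-abelian free group. Both alternatives occur. For $k\geq2$, the group $O(1,k;\Z)$ acts isometrically on the product of a flat Lorentz torus with any compact Riemannian manifold. Schottky subgroups of $O(1,n-1)$ act essentially on the Hopf manifold $(\R^{1,n-1}\setminus\{0\})/\langle 2\,\mathrm{id}\rangle$. Theorem \ref{thm:main} contains the flatness theorems of \cite{Pe17,Pe18}, which are not used in its proof. It does not settle the conjecture when the conformal group is amenable.

The proof also describes the manifolds that are not conformally flat.

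\begin{cor}\label{cor:structure}
Let $(M,g)$ be as in Theorem \ref{thm:main}, and not conformally flat. Then $n\geq4$, and $M$ is locally conformal to a product $L\times N$, where $N$ is Riemannian and $L$ is Lorentzian, of dimension at least $3$ and of constant curvature $K\leq0$. Moreover, $\Conf(M,g)$ is virtually an extension, with compact kernel, of $\PSL(2,\R)$ or of a discrete subgroup of some $\PO(1,d)$.
\end{cor}

\begin{cor}\label{cor:groups}
Let $(M^n,g)$, $n\geq3$, be a smooth compact connected Lorentz manifold.
\begin{enumerate}
\item If a discrete subgroup of $\Conf(M,g)$ is isomorphic to a lattice in a non-compact simple Lie group not locally isomorphic to any $\PO(1,k)$, then $(M,g)$ is conformally flat.
\item If $\pi_1(M)$ is finite, then $\Conf(M,g)$ is amenable.
\end{enumerate}
\end{cor}

The statements about groups in Corollaries \ref{cor:structure} and \ref{cor:groups}(1) combine Theorem \ref{thm:main} with Frances' work on isometry groups \cite{Fr21}.

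\subsection*{Organization of the proof}
Two facts are played against each other. Non-amenability forces random products of conformal maps to be hyperbolic on every compact invariant set (Section \ref{s:prelim}). On the other hand, a conformal map can be controlled along certain pieces of hypersurfaces, which we call plaques. They are conformal analogues of Zeghib's approximately stable leaves \cite{Ze1}. Hyperbolicity provides lightlike segments that cross these plaques, and the behaviour along the segment contradicts the behaviour along the plaque.

In Section \ref{s:nilpotent}, we deduce that if the conformal curvature is everywhere nilpotent, then it vanishes. Otherwise, a curvature invariant defines an invariant metric on an open set, and the problem is to reach all of $M$, including its conformally flat parts. Section \ref{s:bounded} gives the necessary bounds on conformal factors. In Section \ref{s:main}, we spread the invariant metric over $M$ with the help of a local product structure, whose construction is postponed to Section \ref{s:product}.

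\subsection*{Conventions and notations}
Throughout, $(M,g)$ satisfies the hypotheses of Theorem \ref{thm:main} and $G=\Conf(M,g)$. For $f\in G$ we write $(f^*g)_x=\lambda(f,x)^2g_x$, with $\lambda>0$. A sequence in $G$ is \emph{divergent} if it leaves every compact set. We denote by $\NN$ the compact bundle of lightlike lines of $TM$, and by $\Sch$ the Schouten tensor of $g$. We fix a timelike line field. Reversing the sign of $g$ along it gives a Riemannian metric, to which norms, lengths and angles refer. The letters $C,c$ denote positive constants that may change from line to line.

\section{Conformal maps and their random products}\label{s:prelim}

\subsection{The associated Cartan geometry}
Let $(e_0,\dots,e_{n-1})$ be an orthonormal basis of $\R^{1,n-1}$ with $e_0$ timelike, and let $|\cdot|$ be the corresponding Euclidean norm. Put
\[
e_\pm=(e_1\pm e_0)/\sqrt2,\qquad H_0=\Span(e_2,\dots,e_{n-1}),\qquad H=e_-^\perp=\R e_-\oplus H_0 .
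\]
The stabilizer $P<\PO(2,n)$ of the origin of Minkowski space consists of the maps $A\,n_b$, where $A\in\CO(1,n-1)$, $b\in\R^{1,n-1}$ and
\[
n_b(z)=\frac{z+\sca zz b}{D_b(z)},\qquad D_b(z)=1+2\sca bz+\sca bb\sca zz .
\]
We have $n_bn_{b'}=n_{b+b'}$, and the conformal factor of $n_b$ at $z$ is $1/|D_b(z)|$.

Let $\pi:\hM\to M$ be the normal Cartan bundle, a principal $P$-bundle, and let $\omega$ be the Cartan connection \cite{CS}. The group $G$ acts freely and properly on $\hM$, preserving $\omega$. If $z$ is a path in $\R^{1,n-1}$ starting at $0$, consider the curve starting at $\hx\in\hM$ whose velocity is sent by $\omega$ to the infinitesimal translation $z'$. We denote its endpoint by $\hx*z$, when it exists. If $z$ is a vector, the radial path is understood. Let $T_z$ be the translation by the endpoint of $z$. For $p\in P$ without pole on the path, put $p_z=T_{p(z)}^{-1}\,p\,T_z\in P$. The axioms of a Cartan connection give
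\begin{equation}\label{eq:change}
(\hx p)*z=(\hx*p(z))\,p_z .
\end{equation}
The linear part of $p_z$ is the differential $d_zp$.

The orthonormal frames of $g$ whose first vector lies in the chosen timelike line lift to $\hM$ by means of the Levi-Civita connection. We call these lifts \emph{standard frames}. An \emph{$R$-frame} is a point $\hx n_b$ with $\hx$ standard and $|b|\leq R$. The $R$-frames form a compact set, so \eqref{eq:change} yields the following comparison principle, of a kind used systematically in \cite{Fr12}.

\begin{lem}\label{lem:comparison}
For every $R$ there are $\delta=\delta(R)>0$ and $C$ with the following property. Let $\hx,\hy$ be $R$-frames and $f\in G$, with $f\hx=\hy p$. If the paths $z$ and $p(z)$ have length at most $\delta$, then $f$ maps $\pi(\hx*z)$ to $\pi(\hy*p(z))$. Its differential there is $d_zp$, composed on both sides with conformal isomorphisms that are bounded by $C$ together with their inverses.
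\end{lem}

Given $f$ and $x$, the Cartan decomposition of $O(1,n-1)$ provides standard frames $\hx,\hy$ over $x$ and $f(x)$ such that
\begin{equation}\label{eq:normal}
f\hx=\hy\,A\,n_b,\qquad Ae_\pm=\lambda\tau^{\pm1}e_\pm,\qquad A|_{H_0}=\lambda\,\mathrm{id}.
\end{equation}
Here $\lambda=\lambda(f,x)$, $\tau=\tau(f,x)\geq1$, and $d_x\log\lambda(f,\cdot)=-2\sca b\cdot$. We write $p(f,x)=An_b$, and we let $\ell(f,x)\subset T_xM$ be the line corresponding to $e_-$. It is the most contracted line of $d_xf$; if $\tau=1$ we make any choice.

Two computations will be used repeatedly. If $N$ is lightlike, then $u\mapsto\pi(\hx*uN)$ is a lightlike geodesic, and
\begin{equation}\label{eq:null}
An_b(uN)=\frac{u\,AN}{1+2u\sca bN},\quad\text{with conformal factor }\frac{\lambda}{|1+2u\sca bN|}.
\end{equation}
If $z\in H$ and $A$ is as in \eqref{eq:normal}, then
\begin{equation}\label{eq:hyperplane}
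An_{\beta e_-}(z)=Az+\frac{\lambda\beta}{\tau}\sca zz e_-,\quad\text{with conformal factor }\lambda .
\end{equation}
In \eqref{eq:hyperplane}, the differential at $z$ is $A$ composed with a null rotation fixing $e_-$, whose parameter is linear in $\beta z$. In particular its norm is at least $\lambda\tau$.

\begin{dfn}
The \emph{plaque} of radius $\delta$ at a frame $\hz$ is $\{\pi(\hz*z):z\in H,\ |z|\leq\delta\}$. Its \emph{direction} is the element of $\NN$ defined by $e_-$ at $\pi(\hz)$. A family of plaques is \emph{uniform} if its frames are $R$-frames for a common $R$, and it has a common radius, small enough for the plaques to be embedded discs.
\end{dfn}

A uniform family is relatively compact in the smooth topology. Hence, if a curve or hypersurface through $y$ is transverse to $\ell^\perp$, where $\ell\in\NN_y$, then it meets every plaque of the family whose direction is close enough to $\ell$ in $\NN$. They meet near $y$, at an angle bounded below. This persists under small $C^1$ perturbations.

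\subsection{Consequences of non-amenability}
The arguments of this subsection are variations on classical ones of Furstenberg, Kesten and Zimmer.

\begin{lem}\label{lem:nomeasure}
There is a finite symmetric set $S\subset G$, containing $\mathrm{id}$, which preserves no probability measure on $\NN$.
\end{lem}

\begin{proof}
Otherwise, by compactness, $G$ preserves a probability measure $\mu$ on $\NN=\hM/P_0$, where $P_0<P$ is the stabilizer of a lightlike line. The group $P_0$ is amenable. So it carries probability measures $\varphi_j$ that are asymptotically left-invariant in total variation, uniformly on compact sets. Let $s:\NN\to\hM$ be a Borel section with relatively compact image. The images of $\mu\otimes\varphi_j$ under $(\ell,p)\mapsto s(\ell)p$ are asymptotically $G$-invariant in the same sense. Since $G$ acts freely and properly on $\hM$, there is an equivariant Borel map $\hM\to G$. Pushing our measures forward by it, we obtain Reiter's condition for $G$, a contradiction.
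\end{proof}

Let $\nu$ be a symmetric probability measure on a countable subset of $G$, charging every element of $S$, and such that $\sup_x\log\|\Ad p(f,x)\|$ is $\nu$-integrable. \emph{Except in Section \ref{s:product}, we take for $\nu$ the uniform measure on $S$.}

\begin{lem}\label{lem:gap}
Let $G$ act on a manifold $Y$ admitting a continuous equivariant map to $\NN$. Then the operator $\sum_f\nu(f)f$ on square-integrable half-densities of $Y$ has norm $q<1$.
\end{lem}

\begin{proof}
The operator is self-adjoint and $\nu(\mathrm{id})>0$. If its norm were $1$, there would be almost $S$-invariant unit vectors $\phi_j$. The images in $\NN$ of the probability measures $|\phi_j|^2$ would accumulate on an $S$-invariant one.
\end{proof}

Let $X$ be a compact invariant subset of $M$ or $\NN$. It carries an ergodic $\nu$-stationary probability measure. The natural extension of this measure is invariant and ergodic for the skew product
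\[
T:G^\Z\times X\to G^\Z\times X,\qquad T(\alpha,x)=(\mathrm{shift}(\alpha),\alpha_0x).
\]
For $k\in\Z$, let $f_k\in G$ be the element by which $T^k$ acts on $X$. Thus $f_k=\alpha_{k-1}\cdots\alpha_0$ for $k>0$. Let $\chi_\lambda$ and $\chi_\tau\geq0$ be the almost sure growth rates of $\log\lambda(f_k,x)$ and $\log\tau(f_k,x)$ as $k\to+\infty$. The Lyapunov exponents on $TM$ are $\chi_\lambda$ and $\chi_\lambda\pm\chi_\tau$. If $\chi_\tau>0$, the extreme Oseledets spaces are two distinct lightlike lines, and the middle one is their orthogonal.

\begin{lem}\label{lem:exponent}
There is $\chi_0>0$, depending only on $\nu$, such that $|\chi_\lambda|+\chi_\tau\geq\chi_0$ for every ergodic stationary measure.
\end{lem}

\begin{proof}
The cocycle $\Ad p(f,x)$ is block triangular, and its top exponent is $|\chi_\lambda|+\chi_\tau$. Endow $\hM$ with the $G$-invariant volume defined by $\omega$. Fix a standard frame $\hx$ and $R\geq1$. Let $B_R$ be the image of the ball of radius $c/R$ of $\mathfrak{so}(2,n)$ under the exponential map of $\omega$ at $\hx$. There is a fixed compact set $Q\subset\hM$ such that $\|\Ad p(f,x)\|\leq R$ implies
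\[
f(B_R)\subset Q_R:=Q\cdot\{p\in P:\|\Ad p\|\leq R\}.
\]
The ratio $\vol(Q_R)/\vol(B_R)$ is at most $CR^{2m}$, for some $m$ depending only on $n$. Apply Lemma \ref{lem:gap} with $Y=\hM$ to the characteristic functions of $B_R$ and $Q_R$. We find that $\|\Ad p(f_k,x)\|\leq R$ has probability at most $Cq^kR^m$, for every $x$. Any $\chi_0>0$ with $qe^{m\chi_0}<1$ is therefore suitable.
\end{proof}

\section{Nilpotent conformal curvature}\label{s:nilpotent}

Let $W$ be the Weyl tensor if $n\geq4$, and the Cotton tensor if $n=3$. We view it as a $G$-invariant map $W:\hM\to\WW$ with $W(\hx p)=p^{-1}\cdot W(\hx)$. The elements $n_b$ act trivially on $\WW$. If $L\in O(1,n-1)$, then $\lambda L$ acts by $\lambda^{-\kappa}L$, where $\kappa=2$ for $n\geq4$ and $\kappa=3$ for $n=3$.

We say that $W$ is \emph{nilpotent} at $x$ if all homogeneous $O(1,n-1)$-invariant polynomials of positive degree vanish on $W_x$.

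\begin{prop}\label{prop:nilpotent}
If $W$ is nilpotent at every point, then $W=0$.
\end{prop}

In the rest of this section we assume that $W$ is everywhere nilpotent and that $U=\{W\neq0\}\subset M$ is non-empty. We look for a contradiction.

\subsection{The invariant lightlike direction}
Let $\ell$ be a lightlike line. A one-parameter group of boosts for which $\ell$ has weight $1$ decomposes $\WW$ into weight spaces $\WW_{-2},\dots,\WW_2$. The sums $\WW_{\geq j}$ depend only on $\ell$. By the real Hilbert--Mumford criterion \cite{Bi}, a nilpotent vector is contracted to $0$ by a one-parameter group of boosts, so it lies in $\WW_{\geq1}$ for some $\ell$. For a non-zero vector this line is unique, since two distinct lines define opposite filtrations. We get a continuous $G$-invariant line field $x\mapsto\ell_x$ on $U$.

The boundedness of $W$ on standard frames has two consequences. First,
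\begin{equation}\label{eq:direction}
\text{if $x_k$ stays in a compact subset of $U$ and $\lambda(f_k,x_k)\to0$, then }\angle(\ell(f_k,x_k),\ell_{x_k})\to0 .
\end{equation}
Indeed, in the frames \eqref{eq:normal}, the components of $W$ of weight $\leq0$ with respect to $\R e_-$ are $O(\lambda^\kappa)$.

Secondly, for $x\in U$ define $t=t(f,x)$ by requiring that $d_xf$ multiplies norms on $\ell_x$ by $\lambda t$. It then multiplies norms on $\ell_x^\perp/\ell_x$ by $\lambda$, and on $T_xM/\ell_x^\perp$ by $\lambda/t$. Choose a closed ball $V\subset U$ on which the largest $j\in\{1,2\}$ with $W\in\WW_{\geq j}$ is constant. Looking at $\WW_{\geq j}/\WW_{>j}$ gives $t^j\leq C\lambda^\kappa$ on $V$. Hence
\begin{equation}\label{eq:t}
t(f,x)\leq C\lambda(f,x)\qquad\text{whenever }x\in V\text{ and }\lambda(f,x)\leq1 .
\end{equation}

Now apply Lemma \ref{lem:gap} to $Y=U$. The expectation of
\[
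I_k=\int_U\lambda(f_k,\cdot)^{n/2}\,d\!\vol_g=\int_U\lambda(f_k^{-1},\cdot)^{n/2}\,d\!\vol_g
\]
decays exponentially. So we can fix a sequence $f_k=\alpha_{k-1}\cdots\alpha_0$, with $\alpha_i\in S$, and then an interior point $x$ of $V$, such that for large $k$
\begin{equation}\label{eq:decay}
I_k\leq e^{-ck}\qquad\text{and}\qquad\lambda(f_k,x)\leq e^{-ck}.
\end{equation}
For the maps $f_k^{\pm1}$, both $|\log\lambda|$ and $\log\tau$ are $O(k)$, uniformly on $M$.

\subsection{Plaques contracted by the inverse maps}

\begin{lem}\label{lem:inverse}
There is a uniform family of plaques with the following property. For every closed ball $B\subset U$ and all large $k$, it contains a plaque $\Pi_k$, centered at a point $x_k\in B$, such that the angle between its direction and $\ell_{x_k}$ tends to $0$ and $\sup_{\Pi_k}\lambda(f_k^{-1},\cdot)\to0$.
\end{lem}

The point is that the family does not depend on $B$.

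\begin{proof}
By \eqref{eq:decay}, the ball of half radius contains a point $z_k$ where $\lambda(f_k^{-1},\cdot)$ is exponentially small. For $C$ large, the function $\log\lambda(f_k^{-1},z)+Ck|z-z_k|^2$, written in coordinates, attains its minimum over $B$ at an interior point $x_k$. Write \eqref{eq:normal} for $f_k^{-1}$ at $x_k$. Then
\[
\lambda\leq e^{-ck},\qquad\tau\leq e^{Ck},\qquad|b|\leq Ck .
\]
Decompose $b=b_0+\beta e_-$ with $b_0\in e_0^\perp$, and put $\hz=\hx n_{-b_0}$. Then $f_k^{-1}\hz=\hy An_{\beta e_-}$. Let $R_0=\max(1,\pi/\delta(0))$. We claim that $|b_0|\leq R_0$ for large $k$. Granting this, the plaques of a small fixed radius at the frames $\hz$ are as required, by \eqref{eq:hyperplane}, Lemma \ref{lem:comparison} and \eqref{eq:direction}.

Suppose that $|b_0|>R_0$ for infinitely many $k$. Choose a unit vector $\xi\in H_0$ with $\sca{b_0}\xi\leq0$. We estimate $F(u)=W(\hz*u\xi)$, for $0\leq u\leq k$, in two ways.

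We have $D_{-b_0}(u\xi)\geq1+|b_0|^2u^2$. The path $n_{-b_0}(u\xi)$ lies in the Euclidean space $e_0^\perp$, so its length is at most $\pi/(2|b_0|)\leq\delta(0)$. Along it, the differential of $n_{-b_0}$ is a Euclidean similarity of ratio $1/D_{-b_0}(u\xi)$. By \eqref{eq:change}, $F$ is well defined and
\begin{equation}\label{eq:Fsmall}
|F(u)|\leq C(1+u^2)^{-\kappa}.
\end{equation}

On the other hand, put $\zeta(u)=\lambda u\xi+(\lambda\beta/\tau)u^2e_-$. The invariance of $W$ and \eqref{eq:change} give
\[
F(u)=\big(d_{u\xi}(An_{\beta e_-})\big)^{-1}\cdot W(\hy*\zeta|_{[0,u]}).
\]
The first factor acts on $\WW$ as a polynomial in $u$ of degree at most $4$, with coefficients bounded by $e^{Ck}$. On $[0,k]$, both $\zeta'$ and $\zeta''$ are $O(\lambda k^2)$, and $\zeta'''=0$. Since $W$ is smooth, the $i$-th derivative of the second factor is $O((\lambda k^2)^{i/2})$. Hence, for a sufficiently large fixed $j$ and all large $k$, we have $|F^{(j)}|\leq e^{-k}$ on $[0,k]$.

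So $F$ differs by $o(1)$ on $[0,k]$ from a polynomial of degree less than $j$. By \eqref{eq:Fsmall} this polynomial is $o(1)$ on $[k/2,k]$, and therefore at $0$. But $F(0)=W(\hx)$ is bounded away from $0$, because $x_k\in B$. This proves the claim.
\end{proof}

\subsection{A transverse lightlike segment}

\begin{lem}\label{lem:segment}
For infinitely many $k$, there is a lightlike geodesic segment $\gamma_k$ of fixed length, centered at $f_k(x)$ and uniformly transverse to $\ell_{f_k(x)}^\perp$, such that $\inf_{\gamma_k}\lambda(f_k^{-1},\cdot)\to\infty$.
\end{lem}

\begin{proof}
By \eqref{eq:t} and \eqref{eq:decay}, the numbers $t_k=t(f_k,x)$ satisfy $t_ke^{ck/2}\to0$. As in Pliss' lemma, we keep the infinitely many $k$ at which this sequence reaches a new minimum. For them, $t_k/t_j\leq e^{-c(k-j)/2}$ for all $j\leq k$.

The lightlike lines at $z\in U$ other than $\ell_z$ form a Euclidean affine space, directed by $\mathrm{Hom}(T_zM/\ell_z^\perp,\ell_z^\perp/\ell_z)$. The timelike line field gives it an origin. A conformal map acts between these spaces by a similarity of ratio $t$, and elements of $S$ move the origins by a bounded amount. Fix a unit lightlike vector $N\notin\ell_x$. The line spanned by $df_kN$ is at distance at most $C\sum_{j\leq k}t_k/t_j\leq C$ from the origin. So it is uniformly transverse to $\ell_{f_k(x)}^\perp$.

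Write \eqref{eq:normal} for $f_k$ at $x$, and let $a=2|\sca bN|$. Fix $\epsilon>0$ so small that the geodesic $\pi(\hx*uN)$, $|u|\leq\epsilon$, stays in $V$ and is transverse to $\ell^\perp$. By \eqref{eq:t}, the derivative of $f_k$ along it is bounded below wherever $\lambda(f_k,\cdot)\leq1$. In particular $|AN|\geq c$.

We claim that $a\leq C|AN|$. We may assume $a>|AN|/\delta(0)$. Consider the half of the geodesic on which the denominator in \eqref{eq:null} increases. Its image in the model has length at most $\delta(0)$, so Lemma \ref{lem:comparison} applies. At its endpoint we get $|AN|/(1+a\epsilon)^2\geq c$. Hence $a\leq C|AN|^{1/2}\leq C|AN|$.

Now take $\epsilon'$ small and fixed, and restrict to $|u|\leq\epsilon'/|AN|$. By \eqref{eq:null} and Lemma \ref{lem:comparison}, $\lambda(f_k,\cdot)\leq C\lambda(f_k,x)$ on this interval, and its image contains a segment of fixed length centered at $f_k(x)$.
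\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nilpotent}]
After extraction, $\ell_{f_k(x)}$ converges to some $\ell\in\NN_y$, and $\gamma_k$ converges to a segment centered at $y$ and transverse to $\ell^\perp$. Fix a large $j$ in this subsequence and a small ball $B\subset U$ around $f_j(x)$. The plaques $\Pi_k$ of Lemma \ref{lem:inverse} then have directions close to $\ell$, so they meet $\gamma_k$ for large $k$. At the intersection points, $\lambda(f_k^{-1},\cdot)$ tends both to $0$ and to $\infty$.
\end{proof}

\section{Lower bounds for conformal factors}\label{s:bounded}

Define
\[
\rho(x)=\inf_{f\in G}\lambda(f,x)\in[0,1].
\]
This function is upper semi-continuous, and $\rho(x)=\lambda(f,x)\rho(f(x))$. So $\rho^n\vol_g$ is a finite $G$-invariant measure. Let $\Omega$ be the invariant open set of points near which $\rho$ has a positive lower bound. In this section, $V$ is an open set with compact closure in $\Omega$, and $O=G\cdot V$.

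\subsection{Stable plaques}

\begin{lem}\label{lem:plaques}
There are a constant $C$ and a uniform family of plaques $\Pi(f,x)$, indexed by the pairs with $f(x)\in V$, with the following properties. The direction of $\Pi=\Pi(f,x)$ is $\ell(f,x)$, it is contained in $\Omega$, and at each of its points
\[
C^{-1}\rho(x)\leq\rho\leq C\rho(x),\qquad\|df|_{T\Pi}\|\leq C,\qquad\|df\|\geq C^{-1}\rho(x)\tau(f,x).
\]
Moreover, $\lambda\leq C$ and $|b|\leq C\tau$ in \eqref{eq:normal}.
\end{lem}

\begin{proof}
Let $V'\subset\Omega$ be a compact neighbourhood of $\overline V$. If $f(z)\in V'$, then $\lambda(f,z)=\rho(z)/\rho(f(z))\leq C$. Lemma \ref{lem:comparison} thus provides, for each $R$, constants $\Lambda>\lambda$ and $\epsilon>0$ such that the following holds when $f$ is represented by $p$ in $R$-frames over $x$ and $f(x)$. If the conformal factor of $p$ reaches $\Lambda$ at the end of a path $z$, then $z$ or $p(z)$ has length at least $\epsilon$.

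Apply this to a unit lightlike vector $N$, with $a=2|\sca bN|\neq0$, moving towards the pole in \eqref{eq:null}. When the factor reaches $\Lambda$, the two lengths are at most $1/a$ and $\Lambda|AN|/(\lambda a)$. Hence $a\leq C(1+|AN|/\lambda)$. For $N=e_\mp$ this gives
\[
|\sca b{e_-}|\leq C,\qquad|\beta|\leq C\tau,\quad\text{where }\beta=\sca b{e_+}.
\]
Absorb the bounded $e_+$-component of $b$ in the frame at $x$. Then $b=b'+\beta e_-$ with $b'\in H_0$. If $b'\neq0$, the conformal factor along $z=-ub'/|b'|^2$ is $\lambda/(1-u)^2$. When it reaches $\Lambda$, the two lengths are at most
\[
\frac1{|b'|}\qquad\text{and}\qquad\frac{\sqrt{\lambda\Lambda}}{|b'|}+\frac{|\beta|\Lambda}{\tau|b'|^2}.
\]
So $|b'|\leq C$, and we absorb $b'$ in the frame as well.

We are now in the situation of \eqref{eq:hyperplane}, with $\lambda$ and $\lambda\beta/\tau$ bounded. The plaque of a small fixed radius is mapped into $V'$ with bounded derivative. On it, $\lambda(f,\cdot)$ is comparable to $\lambda(f,x)$ and $\|df\|\geq c\lambda\tau$. Since $\rho$ is bounded above and below on $V'$, the lemma follows.
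\end{proof}

Let $(f_k)$ be divergent and let $O'\subset O$ be open and invariant. Since $\rho^n\vol_g$ is finite and invariant, for almost every $x\in O'$ there is a subsequence along which $f_k(x)$ converges in $O'$. Choose $h\in G$ sending the limit into $V$. We call the plaques $\Pi_k=\Pi(hf_k,x)$ \emph{stable plaques} of $(f_k)$ at $x$. The last assertion of Lemma \ref{lem:plaques} and the properness of the action on $\hM$ force $\tau(hf_k,x)\to\infty$. Thus $df_k$ is bounded on $T\Pi_k$, while $\|df_k\|\to\infty$ uniformly on $\Pi_k$. Consequently:
\begin{equation}\label{eq:blocking}
\text{if $v_k$ are unit vectors uniformly transverse to $\Pi_k$, then $|df_kv_k|\to\infty$.}
\end{equation}

\subsection{Stable plaques do not accumulate on an invariant direction}

\begin{lem}\label{lem:key}
Let $D\subset\NN$ be compact and $G$-invariant. Assume that for each $\ell\in D$, with base point $y$, there are non-empty open sets $V_j\subset O$ converging to $y$ with the following property: every divergent sequence has, at almost every $x\in V_j$, stable plaques whose directions are within $1/j$ of $\ell$. Then $D$ is empty.
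\end{lem}

\begin{proof}
Otherwise, take an ergodic stationary measure on $D$ and a typical point $(\alpha,\ell)$ of its natural extension. Let $y$ be the base point of $\ell$. By Lemma \ref{lem:exponent}, $\chi_\lambda$ and $\chi_\tau$ are not both zero. The chain rule gives, for $v\in T_yM$ and $k>0$,
\begin{equation}\label{eq:chain}
|d_y\log\lambda(f_k,\cdot)\,v|\leq C\sum_{0\leq i<k}|df_iv|,
\end{equation}
and similarly for negative times.

\emph{Case 1: $\chi_\tau=0$.} In one of the two directions of time, $\|d_yf_k\|$ decays exponentially. By \eqref{eq:chain}, $b$ stays bounded. Lemma \ref{lem:comparison} shows that $\lambda(f_k,\cdot)\to0$ on a neighbourhood of $y$. This is impossible, since this neighbourhood meets $\Omega$.

If $\chi_\tau>0$, the invariant lightlike line $\ell$ is one of the two extreme Oseledets spaces. Let $N$ be a unit vector spanning the other one. The geodesic $\gamma(u)=\pi(\hy*uN)$, with $\hy$ a standard frame over $y$, is transverse to $\ell^\perp$.

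\emph{Case 2: $\chi_\tau>0$ and $\chi_\lambda=0$.} In one direction of time, $|df_kN|$ decays exponentially. By \eqref{eq:chain} and \eqref{eq:null}, the derivative of $f_k$ along a fixed segment $\gamma([-\epsilon,\epsilon])$ tends to $0$. For large $j$, stable plaques of this sequence at a point of $V_j$ cross the segment. This contradicts \eqref{eq:blocking}.

\emph{Case 3: $\chi_\tau>0$ and $\chi_\lambda\neq0$.} Then $\rho(y)=0$, so $\sup_{V_j}\rho\to0$. Take a limit of stable plaques centered in the sets $V_j$. By Lemma \ref{lem:plaques}, it is a plaque $\Pi_y$ of direction $\ell$ disjoint from $\Omega$. Shrinking the $V_j$, extracting, and changing the sign of $N$ if necessary, we may assume that all $V_j$ lie on the side of $\Pi_y$ to which $N$ points.

Let $\delta=\delta(0)$ and fix $j$ large. Consider stable plaques of any divergent sequence at a point $x\in V_j$, as in the hypothesis. They avoid $\Pi_y$, and they lie in the closed set $\{\rho\geq\rho(x)/C\}$, which does not contain $y$. So they cross $\gamma$ at parameters lying in a compact subset of $(0,\delta/2)$.

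By Poincar\'e recurrence, along a subsequence of positive times we have $f_k(y)\to y$ and $df_kN/|df_kN|\to N$. This subsequence is divergent. Recall that homographies from one bounded interval into another have uniformly bounded derivatives on compact subsets of the interior. Suppose that the image of $[0,\delta]N$ under \eqref{eq:null} has length at most $\delta$ for infinitely many $k$. Then $f_k$ has bounded derivative along $\gamma$ where $\gamma$ crosses its stable plaques, contradicting \eqref{eq:blocking}.

Hence, for large $k$, the curve $f_k(\gamma([0,\delta]))$ contains an initial segment $\gamma_k$ whose length in the model is $\delta$. These segments converge to $\gamma([0,\delta])$, and $f_k^{-1}$ maps $\gamma_k$ homographically into $\gamma([0,\delta])$. The same argument, applied to the stable plaques of $(f_k^{-1})$, contradicts \eqref{eq:blocking} again.
\end{proof}

For a Lorentzian subspace $E\subset T_xM$ of dimension at least $2$, let $\theta(E)$ be the largest angle between two of its lightlike lines. A lower bound on $\theta(E)$ keeps $E$ in a compact set of Lorentzian subspaces.

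\begin{prop}\label{prop:bounded}
\begin{enumerate}
\item The function $\rho$ has a positive lower bound on $O$.
\item If $E$ is a continuous $G$-invariant Lorentzian subbundle over an invariant open set $O'\subset O$, then $\theta(E)$ has a positive lower bound on $O'$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $Y$ be the compact invariant set of limits of sequences $x_j\in O$ with $\rho(x_j)\to0$. For $y\in Y$, the directions of all plaques $\Pi(f_j,x_j)$, for all such sequences $x_j\to y$, converge to the same line $\ell_y$. Indeed, with two different limits, the $j$-th plaque of one sequence would meet the $i$-th plaque of another for all large $i,j$. Lemma \ref{lem:plaques} would give $\rho(x_j)\leq C\rho(x_i')$, which is absurd as $i\to\infty$.

The same argument, applied to the hypersurfaces $h(\Pi(f_j,x_j))$, shows that $\ell_{h(y)}=h(\ell_y)$ for $h\in G$. So $D=\{\ell_y:y\in Y\}$ is invariant, and it is compact by a diagonal argument. It satisfies the hypothesis of Lemma \ref{lem:key}: take for $V_j$ small neighbourhoods of $x_j$ on which $\rho<2\rho(x_j)$, and extract. Thus $Y$ is empty.

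(2) Let $D$ be the set of limits of lightlike lines of $E_{x_j}$, over all sequences with $\theta(E_{x_j})\to0$. It is compact and invariant. If $(f_k)$ is divergent and $f_k(x)$ converges in $O'$, then $df_k$ is bounded on $E_x^\perp$. So the directions of the stable plaques at $x$ accumulate only on lines of $E_x$. Lemma \ref{lem:key} applies, and $D$ is empty.
\end{proof}

\subsection{Propagation around a timelike segment}
The next lemma is a maximum principle. Its geometry is that of the timelike tube theorems of quantum field theory.

\begin{lem}\label{lem:tube}
Assume $n\geq4$. Let $\mathcal C$ be a family of embedded timelike segments of $M$ which is compact in the smooth topology. There is $\delta>0$ such that if a segment of $\mathcal C$ lies in $\Omega$, then so does the ball of radius $\delta$ around its midpoint.
\end{lem}

\begin{proof}
Choose coordinates $(u,z)\in\R\times\R^{n-1}$, with uniform bounds, in which $\partial_u$ is timelike and a central part of the segment is $\{z=0,\ |u|\leq\epsilon\}$. Let $s=|z|/(\epsilon^2-u^2)$. The covector $d|z|$ annihilates $\partial_u$, so it is spacelike. Hence $ds$ is spacelike for $0<s\leq s_0$, with $s_0$ depending only on $\mathcal C$. We show that $\rho$ has a positive lower bound on $\{s\leq s_0\}$.

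Let $f\in G$ and $v=-\log\lambda(f,\cdot)$. The transformation law of the Schouten tensor reads
\begin{equation}\label{eq:schouten}
\nabla^2v=\tfrac12g(dv,dv)\,g-dv\otimes dv+f^*\Sch-\Sch .
\end{equation}
Fix a compact neighbourhood $Q\subset\Omega$ of the segment. There is $v_0\geq0$, independent of $f$, with $v\leq v_0$ on $Q$. Let $m(s)$ be the maximum of $v$ on the closure of the level set of value $s$.

Suppose $m(s)>v_0$. The maximum is attained outside $Q$, at a point where $dv=\mu\,ds$ for some $\mu\in\R$, and $\lambda\leq1$. Write \eqref{eq:normal} at this point. Since $\dim H_0\geq2$, there is a unit spacelike vector $e\in H_0$ with $ds(e)=0$, and $|df(e)|=\lambda\leq1$. By \eqref{eq:schouten} and the second derivative test,
\[
\tfrac12\mu^2g(ds,ds)-C\leq\nabla^2v(e,e)\leq\mu\nabla^2s(e,e)\leq C|\mu| .
\]
So $|\mu|\leq C$, where $C$ depends on $Q$ but not on $f$. It follows that $m(s-h)\geq m(s)-Ch-o(h)$ as $h\to0^+$, whenever $m(s)>v_0$. Since $m$ is continuous and $m(s)\leq v_0$ for small $s$, we get $m\leq v_0+Cs_0$.
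\end{proof}

\section{Proof of the main theorem}\label{s:main}

Assume that $(M,g)$ is not conformally flat. Call a continuous function $\sigma\geq0$ on $M$ \emph{admissible} if $\Sigma=\{\sigma>0\}$ is non-empty, $\sigma$ is smooth on $\Sigma$, and $\sigma g$ is $G$-invariant. By Proposition \ref{prop:nilpotent}, some homogeneous invariant polynomial $I$, of degree $j>0$, does not vanish identically on $W$. Then $\sigma=|I(W)|^{2/(\kappa j)}$ is admissible.

Let $\sigma$ be any admissible function. We have $\lambda(f,x)^2=\sigma(x)/\sigma(f(x))$ on $\Sigma$, so $\Sigma\subset\Omega$. Since $\sigma(f(x))\geq\rho(f(x))^2\sigma(x)$, Proposition \ref{prop:bounded}(1) shows that
\begin{equation}\label{eq:compact}
\text{the $G$-orbit of every compact subset of $\Sigma$ is relatively compact in $\Sigma$.}
\end{equation}
The following proposition is proved in Section \ref{s:product}.

\begin{prop}\label{prop:product}
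There is a smooth $G$-invariant Lorentzian subbundle $E\subset T\Sigma$, of locally constant rank at least $3$, with the following properties.
\begin{enumerate}
\item Every point of $\Sigma$ has a neighbourhood $L\times N$ on which $E=TL$ and $\sigma g=a^2(g_L\oplus g_N)$, where $a>0$ is a function on $N$ and $g_L$ has constant curvature $K\leq0$.
\item In such a neighbourhood, every $G$-invariant measurable function coincides almost everywhere with a function on $N$.
\end{enumerate}
\end{prop}

If $n=3$, then $\sigma g$ has constant curvature, which is impossible for $\sigma=|I(W)|^{2/(\kappa j)}$. So $n\geq4$ from now on.

\subsection{Uniform estimates on $\Sigma$}
Write $g_L\oplus g_N=r^2g$. The function $r=\sigma^{1/2}/a$ is locally defined up to a constant factor. Thus $\Upsilon=d\log r$ and $Kr^2$ are well defined on $\Sigma$, and the Levi-Civita connection of $r^2g$ is globally defined and $G$-invariant. For $g$, the leaves of $E$ are umbilic, and their mean curvature vector $\eta$ is the $E^\perp$-component of the gradient of $\log r$.

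\begin{lem}\label{lem:gauge}
For every $\theta>0$, the quantities $\Upsilon$ and $Kr^2$ are bounded on $\{\theta(E)\geq\theta\}$. Around each point of this set, the leaf of $E$ contains a disc of uniform size. The derivatives of every order of these discs, and of $\Upsilon$ along them, are uniformly bounded.
\end{lem}

\begin{proof}
Let $\gamma$ be a lightlike geodesic of $g$ with unit initial velocity in $E$. It remains in its leaf as long as it remains in $\Sigma$. The Schouten tensor of $g_L\oplus g_N$ vanishes on $(\gamma',\gamma')$. Therefore $\phi=1/r$ satisfies
\[
\phi''+\Sch(\gamma',\gamma')\phi=0 .
\]
Along the leaf, $\phi$ is a constant multiple of $\sigma^{-1/2}$. A solution of a linear equation does not blow up, so $\gamma$ never leaves $\Sigma$. Thus $\phi$ is positive on a fixed interval around $0$, which bounds $|\phi'(0)/\phi(0)|$. It follows that $\Upsilon|_E$ is bounded in terms of $\theta(E)$.

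Put $m^2=g(\eta,\eta)-Kr^2$, a sum of two non-negative terms. By the Gauss equation, the Schouten tensor of a leaf, for the metric induced by $g$, is $\frac12g(\eta,\eta)g+O(1)$. That of $g_L$ is $\frac12Kr^2g$. The transformation law of the Schouten tensor and the Codazzi equation give, along the leaf,
\begin{equation}\label{eq:leaf}
\nabla^{\mathrm{leaf}}(\Upsilon|_E)=\tfrac12m^2g+O(1),\qquad\nabla^\perp\eta=O(1),\qquad d(Kr^2)=2Kr^2\,\Upsilon|_E .
\end{equation}
The terms $O(1)$ are smooth functions of the point, of $E$ and of $\Upsilon|_E$. So they are bounded in terms of $\theta(E)$.

Suppose that $m$ is large at a point where $\theta(E)\geq\theta$. Follow a unit spacelike geodesic of the leaf, with bounded initial velocity, during a time $\epsilon/m$, where $\epsilon=\epsilon(\theta)$ is small. On this interval the velocity stays bounded, $\theta(E)\geq\theta/2$, and $m$ and $\sigma$ change by a factor at most $2$. By \eqref{eq:leaf}, the value of $\Upsilon$ on the velocity increases by at least $\epsilon m/8-C$. Since $\Upsilon|_E$ is bounded, so is $m$.

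Finally, \eqref{eq:leaf} and umbilicity form a closed differential system for $(E,\eta,\Upsilon|_E,Kr^2)$ along the leaves, with smooth coefficients. This gives the remaining assertions.
\end{proof}

\begin{lem}\label{lem:uniform}
The functions $\rho$ and $\theta(E)$ have positive lower bounds on $\Sigma$.
\end{lem}

\begin{proof}
Let $X$ be the closure of an orbit in $\Sigma$. It is compact by \eqref{eq:compact}. For an ergodic stationary measure on $X$ we have $\chi_\lambda=0$, so $\chi_\tau\geq\chi_0$ by Lemma \ref{lem:exponent}. The exponents on $E^\perp$ vanish, so the two extreme Oseledets lines lie in $E$. If $v_\pm$ are unit vectors spanning them, then
\[
2\chi_\tau=\int\big(\log|d\alpha_0v_+|-\log|d\alpha_0v_-|\big)\leq C\max_X\theta(E),
\]
where $C$ depends only on $S$. Hence there is $\theta_0>0$ such that every orbit closure in $\Sigma$ meets $\Sigma_0=\{\theta(E)\geq\theta_0\}$.

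By Lemma \ref{lem:gauge}, each point of $\Sigma_0$ is the midpoint of a timelike segment contained in $\Sigma\subset\Omega$, and these segments belong to a compact family. By Lemma \ref{lem:tube}, the closure of $\Sigma_0$ in $M$ is contained in $\Omega$. Let $V$ be a neighbourhood of this closure, relatively compact in $\Omega$. Then $\Sigma\subset G\cdot V$, and Proposition \ref{prop:bounded} applies.
\end{proof}

\subsection{Spreading the invariant metric}

\begin{lem}\label{lem:spread}
There is a $G$-invariant measure on $M$ whose density is smooth on $M$ and positive on $\overline\Sigma$.
\end{lem}

\begin{proof}
The Levi-Civita connection of $r^2g$ defines a $G$-invariant reduction of $\hM|_\Sigma$ to $\CO(1,n-1)$. For $\xi\in E_x^\perp$, choose $\hx$ in this reduction, let $z$ be the coordinates of $\xi$ in $\hx$, and put $\Phi(\xi)=\pi(\hx*z)$. This does not depend on $\hx$, and $\Phi$ is equivariant. By Lemmas \ref{lem:gauge} and \ref{lem:uniform}, $\Upsilon$ is bounded on $\Sigma$. So $\Phi$ is defined for $|\xi|\leq\delta$, with $\delta$ independent of $x$.

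Let $\psi\geq0$ be a smooth function on $\R$ with $\psi(0)>0$, supported near $0$. On the total space of $E^\perp$ consider the finite $G$-invariant measure
\[
\psi\big(\rho(x)^2g(\xi,\xi)\big)\,d\xi\;\rho(x)^n\,d\!\vol_g(x),
\]
where $d\xi$ is the Lebesgue measure of $(E_x^\perp,\rho(x)^2g)$. By Lemma \ref{lem:uniform}, we can choose $\psi$ so that $|\xi|$ is as small as we wish on its support. Its image $\mu$ under $\Phi$ is $G$-invariant.

To see that $\mu$ is smooth, take a smooth partition of unity on $M$, each function of which is supported in the middle half of a small ball $B$. Disintegrate $\rho^n\vol_g$ on $\Sigma\cap B$ along the connected components $\Delta$ of the intersections of the leaves with $B$. The invariant function $\rho^2/\sigma$ is almost everywhere constant on almost every $\Delta$, by Proposition \ref{prop:product}(2). So on $\Delta$, the function $\rho$ is a constant multiple of $r$, and the conditional measure is a multiple of the volume of $g_L$.

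By Lemma \ref{lem:gauge}, for each $\Delta$ meeting the middle half of $B$, the map $\Phi$ embeds a normal disc bundle of $\Delta$ of uniform radius, with uniform bounds on all derivatives. The contribution of the normalized conditional measure on $\Delta$, cut off by the partition of unity, is therefore a smooth density on $M$. Its $C^k$ norms are bounded independently of $\Delta$. Integrating over $\Delta$ with respect to a finite measure, we see that $\mu$ has a smooth density.

Each contribution is positive on a tube of uniform radius around the part of $\Delta$ where the cut-off function is positive. Every point sufficiently close to $\Sigma$ lies in these tubes for a set of discs of positive measure. So the density of $\mu$ is positive on $\overline\Sigma$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:spread}, there are non-zero invariant measures with smooth density. Summing countably many of them with small coefficients, we find one, $s\vol_g$, whose positivity set $\Sigma$ contains that of every other. The function $s^{2/n}$ is admissible. Applying Lemma \ref{lem:spread} to it gives $\overline\Sigma\subset\Sigma$. Since $M$ is connected, $\Sigma=M$, and $s^{2/n}g$ is a smooth $G$-invariant metric.
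\end{proof}

\subsection{Proof of the corollaries}
We use two results of \cite{Fr21} on smooth compact Lorentz manifolds of dimension at least $3$.
\begin{itemize}
\item If the isometry group has a closed, compactly generated subgroup of exponential growth, then it is virtually an extension, with compact kernel, of $\PSL(2,\R)$ or of a discrete subgroup of some $\PO(1,d)$ (Theorem A there).
\item If a discrete subgroup of the isometry group is isomorphic to a lattice in a non-compact simple Lie group, then that Lie group is locally isomorphic to some $\PO(1,k)$ (Corollary C there).
\end{itemize}
A non-amenable Lie group has an open, compactly generated, non-amenable subgroup, and such a subgroup has exponential growth. Together with Proposition \ref{prop:product} for $\Sigma=M$, this proves Corollary \ref{cor:structure}. Lattices in non-compact simple Lie groups are not amenable, which gives Corollary \ref{cor:groups}(1).

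Finally, suppose that the universal cover $\widetilde M$ is compact and $G$ is not amenable. If $M$ is conformally flat, the developing map is a local diffeomorphism from $\widetilde M$ to the universal cover of the Einstein universe. Otherwise Proposition \ref{prop:product} holds on all of $M$. The local projections to $L$ then patch into a submersion from $\widetilde M$ to Minkowski or anti-de Sitter space. In both cases the target is connected and non-compact, which is impossible. \qed

\section{Existence of a local product structure: Proof of Proposition \ref{prop:product}}\label{s:product}

In this section, all geometric notions refer to $g_0=\sigma g$. This metric on $\Sigma$ is $G$-invariant and has finite volume. The link between large isometry groups and warped products goes back to Gromov and to Zeghib \cite{Ze2}; see also \cite{Fr21}. We need the product structure on the whole of $\Sigma$, for a metric that is only smooth.

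\subsection{Random stable foliations}
We use Zeghib's theorem \cite{Ze1} in the following form. \emph{If $(f_k)$ is divergent, then along a subsequence $\ell(f_k,\cdot)$ converges locally uniformly on $\Sigma$ to a line field $\ell$, and $\ell^\perp$ is tangent to a totally geodesic foliation. Such line fields are locally Lipschitz, with constants independent of the field.}

The theorem is stated for compact manifolds, but \eqref{eq:compact} is all that its proof requires. We recall the argument. On compact subsets of $\Sigma$, the functions $\lambda(f_k,\cdot)^{\pm1}$ are bounded and $\tau(f_k,\cdot)\to\infty$ uniformly. The map $f_k$ has bounded derivative along a disc of uniform size in $\exp_x(\ell(f_k,x)^\perp)$. Hence two limits of such discs cannot cross transversally. These limits are totally geodesic, because they are projections of limits of the totally geodesic graphs of the $f_k$. A diagonal extraction gives the foliation. The Lipschitz bound is a local property of totally geodesic foliations of codimension one \cite{Ze1}.

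Now choose $\nu$ to charge every element of a countable dense subgroup of $G$ containing $S$. The skew product $T$ preserves the finite measure $\nu^\Z\otimes\vol_{g_0}$ on $G^\Z\times\Sigma$. Almost everywhere $\chi_\lambda=0$, so $\chi_\tau>0$ by Lemma \ref{lem:exponent}. Let $\ell^s_\alpha$ and $\ell^u_\alpha$ be the stable and unstable Oseledets lines. They are the limits of $\ell(f_k,\cdot)$ as $k\to\pm\infty$. So, for almost every $\alpha$, they are Lipschitz line fields on $\Sigma$ as in Zeghib's theorem. Their integral curves are lightlike geodesics.

The field $\ell^s_\alpha$ depends only on the future of $\alpha$, and $\ell^u_\alpha$ only on its past. Since $\nu$ is symmetric, they are independent and have the same law. Let $\LL$ be the support of this law in the space of continuous line fields. It is invariant under a dense subgroup, hence under $G$. Put
\[
E_x=\Span\{\ell(x):\ell\in\LL\}.
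\]
We have $\ell^s_\alpha(x)\neq\ell^u_\alpha(x)$ almost everywhere. So the law of $\ell^s_\alpha(x)$ has no atom for almost every $x$, and $\dim E_x\geq3$ for these $x$. The rank of $E$ is lower semi-continuous. Let $\Sigma'$ be the invariant open dense set where it is locally constant. There it is at least $3$.

We use two standard principles.

\smallskip
\noindent\textbf{(H)} \emph{Hopf's argument.} A $T$-invariant measurable function is essentially constant along almost every integral curve of $\ell^u_\alpha$. A $T$-invariant measurable section of the Euclidean bundle $(\ell^u_\alpha)^\perp/\ell^u_\alpha$ is essentially parallel along almost every such curve. Indeed, isometries are affine on geodesics, so segments of these curves shrink to points in negative time. Moreover, the orbits of two typical points return simultaneously to a Lusin set. Fubini's theorem applies because $\ell^u_\alpha$ is Lipschitz.

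\smallskip
\noindent\textbf{(O)} A $T$-invariant measurable subbundle of a tensor bundle is the sum of its intersections with the Oseledets spaces. These are the eigenspaces of the infinitesimal boost $\ell^s_\alpha\wedge\ell^u_\alpha$. So this boost preserves invariant subbundles. It annihilates invariant sections, which have exponent zero. The bivectors $\ell\wedge\ell'$, with $\ell,\ell'\in\LL$, span $\mathfrak{so}(E)$. Hence, over $\Sigma'$, the algebra $\mathfrak{so}(E)$ preserves every continuous $G$-invariant subbundle and annihilates every continuous $G$-invariant tensor.

\begin{lem}\label{lem:smooth}
For almost every $\alpha$, the field $\ell^s_\alpha$ is smooth on $\Sigma'$. In particular, $E$ is smooth on $\Sigma'$.
\end{lem}

\begin{proof}
Let $Z$ be a local Lipschitz section of $\ell^s_\alpha$, and let $X$ satisfy $g_0(Z,X)=1$. Since $(\ell^s_\alpha)^\perp$ is totally geodesic, the class
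\[
w=[\nabla_XZ]\in(\ell^s_\alpha)^\perp/\ell^s_\alpha
\]
does not depend on these choices. It is defined almost everywhere and is $T$-invariant. We identify both $(\ell^s_\alpha)^\perp/\ell^s_\alpha$ and $(\ell^u_\alpha)^\perp/\ell^u_\alpha$ with $(\ell^s_\alpha\oplus\ell^u_\alpha)^\perp$.

Let $\gamma$ be an affinely parametrized integral curve of $\ell^u_\alpha$, in the open set where $\ell^u_\alpha\neq\ell^s_\alpha$. Normalize $Z$ along it by $g_0(Z,\gamma')=1$. Then $\nabla_{\gamma'}Z=w$, and (H) gives
\begin{equation}\label{eq:ode}
\nabla_{\gamma'}\nabla_{\gamma'}Z\in\R\gamma'
\end{equation}
for almost every $\gamma$. This says that $Z$ modulo $\gamma'$ is an affine function in a parallel frame. That is a closed condition, so it holds for every $\gamma$. As $Z$ is lightlike, it is smooth along $\gamma$. The leaves of $(\ell^s_\alpha)^\perp$ near $\gamma$ are the hypersurfaces $\exp_{\gamma(u)}(Z(u)^\perp)$, so the foliation is smooth there.

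Finally, by independence, for almost every future the admissible pasts give a dense set of fields $\ell^u_\alpha$ in $\LL$. At each point of $\Sigma'$, one of them differs from $\ell^s_\alpha$.
\end{proof}

\subsection{The product structure on $\Sigma'$}
Apply (O) to the covariant derivative of the projection onto $E$. In dimension at least $3$, the only $\mathfrak{so}(E)$-invariant bilinear forms on $E$ are the multiples of $g_0$. So $E$ is integrable with umbilic leaves, and $E^\perp$ is integrable with totally geodesic leaves. By (O) again, the mean curvature vector $\eta_0$ of the leaves of $E$ is parallel in their normal bundle. Under these conditions $g_0$ is locally a warped product \cite{PR}, which we write as $a^2(g_L\oplus g_N)$ with $a$ a function on $N$. The curvature of the leaves is $\mathfrak{so}(E)$-invariant at each point. By Schur's lemma, $g_L$ has constant curvature $K$.

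Let $\mathfrak h$ be the Lie algebra of local Killing fields of $L$. They are Killing fields of $g_0$.

\begin{lem}\label{lem:killing}
We have $K\leq0$. Locally on $\Sigma'$, each $\ell\in\LL$ is tangent to a non-zero element of $\mathfrak h$, unique up to a factor. These elements span an ideal $\mathfrak s$ of $\mathfrak h$.
\end{lem}

\begin{proof}
Take a typical $\ell^s_\alpha$. Its orthogonal foliation contains $E^\perp$, so it is the pull-back of a smooth foliation of $L$ by lightlike geodesic hypersurfaces. The $E$-component $w^E$ of $w$ is the corresponding invariant of the foliation induced on a leaf of $E$. The function $g_0(w^E,w^E)$ is $T$-invariant and depends only on $x$ and the future of $\alpha$. By (O), its differential vanishes on $\ell^u_\alpha$ for almost every past, hence on $E$. So it is constant on each leaf. Fix a leaf, and normalize $a=1$ on it.

Realize $L$ in Minkowski space if $K=0$, and in the quadric $\sca xx=1/K$ otherwise. The hypersurfaces of the foliation have equations $\sca x{p(u)}=c(u)$, with $p(u)$ lightlike and $c=0$ if $K\neq0$. Put $h=\sca x{p'}-c'$. Modulo $p$, we find
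\[
w^E=-\frac{p'-Khx}{h},\qquad g_0(w^E,w^E)=\frac{\sca{p'}{p'}}{h^2}-K .
\]
Suppose $\sca{p'}{p'}\neq0$. Then $h$ is constant on the hypersurface. Its gradient is $p'-Khx$, so $p'-Khx\in\R p$ for all $x$ in the hypersurface. For $K=0$ this gives $\sca{p'}{p'}=0$. For $K\neq0$ it is impossible, since the hypersurface has dimension at least $2$. Thus $\sca{p'}{p'}=0$ in all cases, and $K=-g_0(w^E,w^E)\leq0$.

If $K=0$, then $p'\in\R p$, so $\ell^s_\alpha$ is spanned by a translation. If $K<0$, parametrize the foliation along a lightlike geodesic $\gamma(u)=x_0+uX$ satisfying \eqref{eq:ode}, with $\sca pX=1$. Then \eqref{eq:ode} becomes $p''\in\R X$. Since $\sca{p''}p=-\sca{p'}{p'}=0$, we get $p''=0$. So $p\wedge p'$ is constant, and the Killing field that it defines spans $\ell^s_\alpha$.

Passing to limits of normalized Killing fields, we obtain the assertion for every $\ell\in\LL$. Uniqueness holds because two pointwise proportional Killing fields have constant ratio.

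The $1$-jets of the elements of $\mathfrak s$ form a continuous $G$-invariant subbundle of $T\Sigma'\oplus\mathrm{End}(T\Sigma')$. By (O), $\mathfrak s$ is normalized by the isotropy subalgebra $\mathfrak{so}(E_x)\subset\mathfrak h$ of every point $x$. These subalgebras generate $\mathfrak h$.
\end{proof}

Let $d=\dim L\geq3$. A non-zero ideal of the Poincar\'e algebra contains the translations. A non-zero ideal of $\mathfrak{so}(2,d-1)$ is either the whole algebra or a simple factor of $\mathfrak{so}(2,2)$. In every case,
\begin{equation}\label{eq:transitive}
\mathfrak s\text{ spans the tangent space at every point of the model space of }L .
\end{equation}

\subsection{Extension to $\Sigma$}
It remains to show that $\Sigma'=\Sigma$. In a connected component of $\Sigma$, consider the open set where $E$ has its maximal rank $d$. It is contained in $\Sigma'$. If it is not the whole component, there is a smooth path $c:[0,1]\to\Sigma$ such that $E$ has rank $d$ on $c([0,1))$ and smaller rank at $c(1)$.

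Apply Proposition \ref{prop:bounded}(2), with $V$ a relatively compact neighbourhood of the path and $O'=\Sigma'\cap G\cdot V$. It shows that $\theta(E)$ is bounded below along $c([0,1))$. The vector $\eta_0$ is the $E^\perp$-component of $w$, so it is bounded by the Lipschitz estimate. Hence $a^{\pm1}$ and $d\log a$ are bounded along the path, and so is the connection of $g_L\oplus g_N$.

It follows that a frame of $E$ which is parallel for this connection converges to a linearly independent family at $c(1)$. The $E$-component of $c'$ has bounded coordinates in this frame. So the projection of $c|_{[0,1)}$ to $L$ develops to a curve in the model space that converges, together with its parallel frame.

By \eqref{eq:transitive}, there are $\ell_1,\dots,\ell_d\in\LL$ whose Killing fields are independent at the limit point in the model. Continued along $c$, these Killing fields converge to independent vectors at $c(1)$. By continuity, the limits span the lines $\ell_i(c(1))$. Thus $E$ has rank $d$ at $c(1)$, a contradiction.

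This proves Proposition \ref{prop:product}(1). For (2), it suffices to consider a bounded invariant function. By (H), its weak derivative along almost every field $\ell^u_\alpha$ vanishes. These fields are smooth, and locally finitely many of them span $E$. So the function coincides almost everywhere with a function on $N$. \qed

\begin{thebibliography}{DFMPZ}

\bibitem[Bi]{Bi} D. Birkes, \emph{Orbits of linear algebraic groups}, Ann. of Math. \textbf{93} (1971).

\bibitem[\v CS]{CS} A. \v Cap and J. Slov\'ak, \emph{Parabolic geometries I}, Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.

\bibitem[DFMPZ]{DFMPZ} S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing and A. Zeghib, \emph{A local Lorentzian Ferrand--Obata theorem for conformal vector fields}, arXiv:2511.03713.

\bibitem[Fe]{Fe} J. Lelong-Ferrand, \emph{Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes}, Acad. Roy. Belg. Cl. Sci. M\'em. \textbf{39} (1971).

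\bibitem[Fr05]{Fr05} C. Frances, \emph{Sur les vari\'et\'es lorentziennes dont le groupe conforme est essentiel}, Math. Ann. \textbf{332} (2005).

\bibitem[Fr12]{Fr12} C. Frances, \emph{D\'eg\'en\'erescence locale des transformations conformes pseudo-riemanniennes}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[Fr15]{Fr15} C. Frances, \emph{About pseudo-Riemannian Lichnerowicz conjecture}, Transform. Groups \textbf{20} (2015).

\bibitem[Fr21]{Fr21} C. Frances, \emph{Isometry group of Lorentz manifolds: a coarse perspective}, Geom. Funct. Anal. \textbf{31} (2021); arXiv:2102.09213.

\bibitem[FM]{FM} C. Frances and K. Melnick, \emph{The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds}, J. Reine Angew. Math. \textbf{803} (2023).

\bibitem[Me]{Me} L. Mehidi, \emph{Conformal quotients of plane waves, and Lichnerowicz conjecture in a locally homogeneous setting}, arXiv:2503.08614.

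\bibitem[MP]{MP} K. Melnick and V. Pecastaing, \emph{The conformal group of a compact simply connected Lorentzian manifold}, J. Amer. Math. Soc. \textbf{35} (2022), 81--122.

\bibitem[Ob]{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971).

\bibitem[Pe17]{Pe17} V. Pecastaing, \emph{Essential conformal actions of $\PSL(2,\R)$ on real-analytic compact Lorentz manifolds}, Geom. Dedicata \textbf{188} (2017).

\bibitem[Pe18]{Pe18} V. Pecastaing, \emph{Lorentzian manifolds with a conformal action of $\mathrm{SL}(2,\R)$}, Comment. Math. Helv. \textbf{93} (2018).

\bibitem[Pe20]{Pe20} V. Pecastaing, \emph{Conformal actions of higher rank lattices on compact pseudo-Riemannian manifolds}, Geom. Funct. Anal. \textbf{30} (2020).

\bibitem[PR]{PR} R. Ponge and H. Reckziegel, \emph{Twisted products in pseudo-Riemannian geometry}, Geom. Dedicata \textbf{48} (1993).

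\bibitem[Ze1]{Ze1} A. Zeghib, \emph{Isometry groups and geodesic foliations of Lorentz manifolds. Part I: Foundations of Lorentz dynamics}, Geom. Funct. Anal. \textbf{9} (1999); arXiv:dg-ga/9711015.

\bibitem[Ze2]{Ze2} A. Zeghib, \emph{Isometry groups and geodesic foliations of Lorentz manifolds. Part II: Geometry of analytic Lorentz manifolds with large isometry groups}, Geom. Funct. Anal. \textbf{9} (1999); arXiv:dg-ga/9711020.

\end{thebibliography}

\end{document}
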